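# Four unknowns and three quantifiers suffice for Diophantine undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every recursively enumerable set has a Diophantine representation with four natural-number unknowns. Every such set is also defined by a formula $\exists v\,\forall x\;P(p,v,x)>0$ with a single polynomial $P$. Hence the Diophantine prefixes $\exists\exists\exists\exists$, $\exists\forall\exists$ and $\forall\exists\exists$ are undecidable over $\mathbb N$. The result for $\exists\forall\exists$ disproves a conjecture of Rojas.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. A quantifier prefix $\mathsf Q_1\cdots\mathsf Q_n$ is *undecidable* if no algorithm decides the sentences $\mathsf Q_1x_1\cdots\mathsf Q_nx_n\;f=0$, where $f$ is an integer polynomial and the variables range over $\mathbb N$. Rojas [9] asks where undecidability begins. He suggests that for Hilbert's tenth problem it begins at three unknowns, and he shows that $\exists\forall\exists$ is decidable for generic $f$.

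**Known results on the number of unknowns.** Recursively enumerable (r.e.) sets are Diophantine [1, 5]. Matiyasevich and Robinson [7] showed that 13 natural unknowns suffice, and Matiyasevich lowered this to 9 (see [4]). Sun obtained 11 integer unknowns [10], and recently 8 natural or 9 integer unknowns [12]. Most recently, Sun and Xie obtained five integer unknowns, which also gives five natural unknowns. I know their result only as reported in [13], and I know of no smaller bound over $\mathbb N$.

**Known results on mixed prefixes.** Jones [3] proved that $\forall\exists$ is decidable. Work of Matiyasevich, Robinson and Jones gives undecidable prefixes of length four, such as $\exists\exists\forall\exists$ [6]. Sun's account [11] lists as open the cases $\forall\exists\exists$, $\exists\forall\exists$, and $\exists\forall\exists$ with $\forall$ bounded. Rojas [8, Conjecture 3] conjectured that $\exists\forall\exists$ is decidable.

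Throughout, $\mathcal S$ is an r.e. set of tuples $p$ of natural numbers, of a fixed length.

**Theorem 1.** *There is an integer polynomial $P$ such that*
$$p\in\mathcal S\iff\exists x_1,x_2,x_3,x_4\in\mathbb N\quad P(p,x_1,x_2,x_3,x_4)=0 .$$

In particular, Hilbert's tenth problem is undecidable in four natural unknowns. By Putnam's trick $p(1-P^2)$, the primes are the positive values of a polynomial in five natural variables.

**Theorem 2.** *There is an integer polynomial $P$ such that*
$$p\in\mathcal S\iff\exists v\in\mathbb N\;\forall x\in\mathbb N\quad P(p,v,x)>0 .$$
*The equivalence remains true with $x$ bounded by a suitable polynomial in $p$ and $v$.*

**Corollary 3.** *The prefixes $\exists\forall\exists$ (with $\forall$ bounded or not), $\forall\exists\exists$, $\exists^4$ and $\forall^4\exists$ are undecidable.*

*Proof.* Take $\mathcal S$ nonrecursive and apply the theorems and their negations. The conditions $P>0$, $P\le0$ and $P\ne0$ are expressed by $\exists y\,(P=y+1)$, $\exists y\,(P+y=0)$ and $\exists y\,(P^2=y+1)$. ∎

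This settles all three cases listed in [11]. A final $\forall$ can always be eliminated, so the only prefixes left open are $\exists^2$, $\exists^3$, $\forall^2\exists$ and $\forall^3\exists$. I do not settle the case of three unknowns, and I do not improve the bound five over $\mathbb Z$.

**Sources of ideas.** Choosing the parameter of a Pell equation by the Chinese remainder theorem is Matiyasevich's device [5]. Reading ratios of indices from expansions of Pell numbers goes back to [5] and Denef [2]; truncated logarithms serve this purpose in the recent work over $\mathbb Q$ (see [13]). Section 6 adapts the relation-combining method of [7]. The digit coding and the product of intervals in Section 7 come from Matiyasevich and Robinson (see [11, §2]). The proofs use only the theorem of [1, 5] and classical number theory.

## 2. A normal form

**Lemma 4.** *There are forms*
$$H_i(z)=\sum_{g=0}^r b_{ig}(p)\,z_g^{\nu_i}\qquad(1\le i\le h),\qquad \nu_i\in\{1,2\},\quad b_{ig}\in\mathbb Z[p],$$
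*such that $p\in\mathcal S$ if and only if they have a common zero $z\in\mathbb Z^{r+1}$ with $z_0=1$.*

*Proof.* By [1, 5] and the four-square theorem, $\mathcal S$ is defined by an equation in integer unknowns. Naming intermediate products turns it into a system of degree at most two. Homogenize with $z_0$ and double each equation. For each mixed product, introduce an unknown $z=z_g+z_{g'}$ and replace $2z_gz_{g'}$ by $z^2-z_g^2-z_{g'}^2$. ∎

By homogeneity, a zero with $z_0=-1$ serves equally well.

The proof of Theorem 1 occupies Sections 3–6, and runs as follows. The first unknown is a Pell number that determines an index $k$. The second is a Pell number whose index has independent residues $j_0,\dots,j_r$ modulo several linear forms in $k$. An inequality forces the third unknown $c$ to equal an explicit expression in these residues. Congruences then force $j_0^2=k$ and show that the ratios $j_g/j_0$ solve a rescaling of the system in Lemma 4. The fourth unknown merges all the conditions into one equation.

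## 3. Pell numbers

For $n\in\mathbb Z$, define integer polynomials $\chi_n,\psi_n$ by
$$(G+\sqrt{G^2-1})^n=\chi_n(G)+\psi_n(G)\sqrt{G^2-1}.$$
Thus $\chi_n=\chi_{-n}$ is the Chebyshev polynomial. We use these standard facts.

* For every integer $G$, the integer solutions of $Z^2-(G^2-1)Y^2=1$ are $\pm(\chi_n(G),\psi_n(G))$, $n\in\mathbb Z$.
* $\chi_n(\chi_j(G))=\chi_{nj}(G)$, $\chi_n(1)=1$, $\psi_n(1)=n$, and $\chi_{2n}=2\chi_n^2-1$.
* For odd $n$, $\chi_n(G)\equiv\pm nG\pmod{G^3}$.
* The coefficient of $G^i$ in $\chi_n(G)$ has absolute value at most $|n|^i$.

For an integer $a\ge3$, put $D=a^2-1$, $\varepsilon=a+\sqrt D$ and $\chi_n=\chi_n(a)$. Then $\chi_n\equiv1\pmod{a-1}$, and $\chi_{n+1}\ge a\chi_n$ for $n\ge0$. In $\mathbb Z[\sqrt D]$ we have
$$\varepsilon^{2L}\equiv-1\pmod{\chi_L},\tag{1}$$
because $\varepsilon^{2L}+1=2\chi_L\varepsilon^L$. Hence, for $L\ge1$,
$$\chi_{s+2qL}\equiv(-1)^q\chi_s\pmod{\chi_L},\qquad 0<\chi_s\le\chi_L/a\quad\text{if }|s|<L.\tag{2}$$
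Reducing both indices to $[0,L]$ by (2) and comparing sizes gives
$$\chi_i\equiv\pm\chi_j\pmod{\chi_L}\ \Longrightarrow\ i\equiv\pm j\pmod{2L}.\tag{3}$$

Let $k=2\kappa+1$ with $\kappa\ge0$, and put $x=\psi_\kappa(a)$, $y=\chi_\kappa(a)$. Let $\mathcal R$ be the ring of *integer-valued* functions of $(a,k)$ that are given by polynomials in $x,y$ whose coefficients lie in $\mathbb Q(a)$ and have no pole at $a\ge3$. We have
$$\varepsilon^{\pm k}=\varepsilon^{\pm1}(y\pm x\sqrt D)^2.\tag{4}$$
So $\varepsilon^L\in\mathcal R[\sqrt D]$ and $\chi_L\in\mathcal R$ for every *linear form* $L=\alpha k+\beta$ with fixed integers $\alpha,\beta$. We write $L(1)=\alpha+\beta$.

**Lemma 5.** *Let $l,l'$ be linear forms with $l(1),l'(1)$ odd, and let $1\le i<i'$. Then any two of $\chi_{2^il}$, $\chi_{2^{i'}l'}$ and $a-1$ generate the unit ideal of $\mathcal R$.*

*Proof.* For the pairs involving $a-1$, note that $(\chi_L-1)/(a-1)\in\mathcal R$.

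For the remaining pair, write $l=\alpha k+\beta$ and $l'=\alpha'k+\beta'$. Put $\Delta=\alpha\beta'-\alpha'\beta$ and $\eta=\varepsilon^{2^{i'+1}}$. Work in $\mathcal R[\sqrt D]$ modulo the two elements. By (1), $\eta^l=1$ and $\eta^{l'}=-1$. The identities
$$\alpha l'-\alpha'l=\Delta,\qquad l'(1)\,l-l(1)\,l'=2\Delta\kappa$$
give $\eta^{2\Delta}=1$ and $\eta^{2\Delta\kappa}=-1$.

On the other hand, $\eta^{2\Delta}-1$ divides $\eta^{2\Delta\kappa}-1$ in $\mathcal R[\sqrt D]$. Indeed, for $\Delta\ne0$ the quotient takes values in $\mathbb Z[\sqrt D]$, and it is a polynomial in $a,x,y,\sqrt D$ divided by the nonzero norm of $\eta^{2\Delta}-1$. Thus $2=0$ in the quotient ring. Now $\chi_{2n}=2\chi_n^2-1$ gives $1=0$. Taking rational parts of the resulting Bézout identity finishes the proof. ∎

## 4. The system

### Moduli

Take the forms of Lemma 4. Put
$$N=h+4,\qquad\alpha=2N+60,\qquad Q_0=1,\qquad Q_g=2^{g+8}\quad(1\le g\le r).$$
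Choose distinct integers $\beta_0,\dots,\beta_r>2\alpha$ with every $\alpha+\beta_g$ prime. Put $l_g=\alpha k+\beta_g$ and $L_g=2^{g+6}l_g$, so that $4L_g=Q_gl_g$ for $g\ge1$. Define
$$\sigma=\chi_{2k},\qquad\mu=\chi_{4k}\chi_{16(k+2)},\qquad\mu'=\chi_{8k}\chi_{32(k+2)},\qquad m_g=\chi_{L_g},\qquad m=\prod_{g=0}^r m_g.$$
All the displayed factors $\chi_L$ are odd, and $2$ is invertible modulo each of them in $\mathcal R$. By Lemma 5, these factors and $a-1$ are pairwise comaximal in $\mathcal R$.

### Laurent polynomials

We use Laurent polynomials in $E,T,X$ over $\mathbb Z[p]$. Call one *symmetric* if it is unchanged when all three variables are inverted. For a symmetric $\varphi=\sum_\tau\omega_\tau E^{\tau_1}T^{\tau_2}X^{\tau_3}$ and $j\in\mathbb Z$, put
$$\varphi[j]=\varphi(\varepsilon,\varepsilon^k,\varepsilon^j)=\sum_\tau\omega_\tau\,\chi_{\tau_1+\tau_2k+\tau_3j}\in\mathbb Z.$$
For a linear form $L=uk+u'$, let $V_L=T^uE^{u'}+T^{-u}E^{-u'}$. Its value is $2\chi_L$. Put
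$$\hat\sigma=V_{2k},\qquad\hat\mu=V_{4k}V_{8k}V_{16(k+2)}V_{32(k+2)},\qquad\Pi=\hat\sigma^N\hat\mu.$$
The coefficients of $\Pi$ are nonnegative. Its extreme powers of $T$ are $T^{\pm\alpha}$, and their coefficients are powers of $E$.

Let $H_i^*(z)=\sum_gb^*_{ig}z_g^{\nu_i}$ be $H_i(z_0/Q_0,\dots,z_r/Q_r)$ with denominators cleared. Choose $\lambda\in\mathbb Z[X^{\pm1}]$ with
$$\lambda(X^{-1})=-\lambda(X),\qquad\lambda(\exp u)=\lambda_0u+O(u^N),\qquad\lambda_0\ne0.$$
To obtain one, truncate the Taylor series of $\operatorname{arsinh}$, substitute $(X-X^{-1})/2$, and clear denominators. With $\delta_{g0}$ the Kronecker symbol, define the symmetric polynomials
$$\Gamma_g(T,X)=\delta_{g0}(X^2+X^{-2})^N+\hat\sigma\,(2-X^8-X^{-8})^N+\sum_{i=1}^h b^*_{ig}\,\hat\sigma^{\,i+1}\lambda(T^8)^{2-\nu_i}\lambda(X^8)^{\nu_i},$$
$$f_g=\hat\mu\,\Gamma_g+\delta_{g0}\,\hat\sigma^N(X+X^{-1}).$$

**Lemma 6.** *Fix $p$, an odd $e>0$, and $z\in\mathbb Z^{r+1}$ with $z_0=\pm1$. Define $F\in\mathbb Z[U]$ by*
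$$F\Big(\frac{X^2+X^{-2}}2\Big)=\sum_g\Gamma_g(X^e,X^{z_g}).$$
*Then $U^N$ divides $F$ if and only if $H^*_i(z)=0$ for all $i$.*

*Proof.* The right side is symmetric and has only even exponents, so $F$ exists and is an integer combination of Chebyshev polynomials.

Put $X^2=\sqrt{-1}\,\exp u$. Then $U=\sqrt{-1}\,\sinh u$ and $\hat\sigma=2\chi_e(U)$ both have a simple zero at $u=0$, and $X^8=\exp 4u$. Therefore
$$F(U)=16\lambda_0^2u^2\sum_{i=1}^h\hat\sigma^{\,i+1}e^{2-\nu_i}H_i^*(z)+O(u^N).$$
If $H_i^*(z)\ne0$, the $i$-th term has order exactly $i+3<N$. These orders are distinct. ∎

Call a subset of $\mathbb Z^3$ *connected* if any two of its points are joined by unit steps within it.

**Lemma 7.** *For each $g$ there is a symmetric $\varphi_g\equiv V_{L_g}f_g\pmod\Pi$ with these properties.*

1. *Its coefficients $\omega_{g\tau}(p)$ are positive for all $p$ and all $\tau$ in its support.*
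2. *Its support is connected and contains $(0,0,0)$ and $(0,0,L_g(1))$.*
3. *On its support, $|\tau_2|\le3\alpha$.*

*Proof.* Multiply $f_g$ by one of the two monomials of $V_{L_g}$. Reduce the product modulo $\Pi$ until all $T$-exponents lie in $[-\alpha,\alpha]$. Adding the image under inversion gives a symmetric $\rho\equiv V_{L_g}f_g\pmod\Pi$.

Let $\mathcal B$ be the set of lattice points in $[-B,B]\times[-2\alpha,2\alpha]\times[-B,B]$. For large $B$, every translate of $\mathcal B$ by an exponent of $\Pi$ contains $(0,0,0)$, $(0,0,L_g(1))$ and the support of $\rho$. Take
$$\varphi_g=\rho+C(p)\,\Pi\sum_{\tau\in\mathcal B}E^{\tau_1}T^{\tau_2}X^{\tau_3},$$
where the integer polynomial $C(p)$ exceeds the absolute values of all coefficients of $\rho$. The support of $\varphi_g$ is the union of those translates. ∎

Put $\Omega=\sum_{g,\tau}\omega_{g\tau}$ and $K=(r+1)4^N$. From now on, $a=a(p)$ is a fixed integer polynomial. We choose it to exceed each of $2\Omega+1$, $K$, and the sum of the absolute values of all coefficients of the $\Gamma_g$.

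### The conditions

Let $\gamma\in\mathcal R[c]$ be $c$ times an inverse of $4m(2\sigma)^N$ modulo $\mu\mu'$. By the Chinese remainder theorem in $\mathcal R$, choose $G\in\mathcal R[c]$ with
$$G\equiv a\pmod{m\mu},\qquad G\equiv\gamma\pmod{\mu'},\qquad G\equiv1\pmod{\sigma^N}.$$
In $\varphi_g(\varepsilon,\varepsilon^k,X)$, replace each $X^{\pm i}$ with $i\ge0$ by $(Z\pm Y\sqrt D)^{Q_gi}$. By symmetry the result $\Phi_g$ lies in $\mathcal R[p,Z,Y]$. Finally, write $\sum_gL_g=Ak+A'$.

Consider the following conditions on an odd $k>0$ and integers $c,Y,Z$:

* **(C0)** $0\le c<y^{2A-1}$ and $Z^2-(G^2-1)Y^2=1$.
* **(C1)** $c\equiv\Omega\pmod{a-1}$.
* **(C2)** $c\equiv(m/m_g)\Phi_g\pmod{m_g}$ for $0\le g\le r$.
* **(C3)** $Z\equiv\gamma\pmod\mu$ and $Z\equiv\chi_k\pmod{\mu'}$.
* **(C4)** $c(cY-1)\equiv0\pmod{\sigma^N}$.

**Proposition 8.** *There is a constant $k_0$, independent of $p$, such that a solution of (C0)–(C4) with $k\ge k_0$ implies $p\in\mathcal S$. Conversely, if $p\in\mathcal S$, there are solutions with $k$ arbitrarily large.*

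## 5. Proof of Proposition 8

Both directions pass through an exact equality
$$c=\sum_g\frac m{m_g}\,\varphi_g[j_g],\qquad j_g\in\mathbb Z.\tag{5}$$
Suppose (5) holds, and put $\Gamma=\sum_g\Gamma_g[j_g]$. Lemma 7 gives $c\equiv2m\sum_gf_g[j_g]\pmod{\sigma^N\mu\mu'}$. Hence
$$\gamma\equiv\chi_{j_0}\pmod{\mu\mu'},\qquad c\equiv32m\mu\mu'\,\Gamma\pmod{\sigma^N}.\tag{6}$$
Here $32m\mu\mu'$ is prime to $\sigma$. The definition of $\Gamma_g$ also gives
$$\Gamma\equiv(2\chi_{2j_0})^N+2\sigma\sum_g(2-2\chi_{8j_g})^N\pmod{\sigma^2}.\tag{7}$$

### A solution implies $p\in\mathcal S$

By (C0), $(Z,Y)=\pm(\chi_n(G),\psi_n(G))$ for some $n$.

**Step 1: (5) holds with $Q_g\mid j_g$ and $|j_g|<k$.**

Modulo $m_g$ we have $Z+Y\sqrt D\equiv\pm\varepsilon^n$, which by (1) is congruent to a power of $\varepsilon$. Also $\varepsilon^{4L_g}\equiv1$ and $Q_g\mid4L_g$. So there is a multiple $j_g$ of $Q_g$ with $|j_g|\le2L_g$ and $\Phi_g\equiv\varphi_g[j_g]\pmod{m_g}$.

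For $\tau$ in the support of $\varphi_g$, write
$$s_{g\tau}=\tau_1+\tau_2k+\tau_3j_g=s'_{g\tau}+2qL_g,\qquad|s'_{g\tau}|\le L_g.$$
Put $\zeta_{g\tau}=0$ if $|s'_{g\tau}|=L_g$, and $\zeta_{g\tau}=(-1)^q$ otherwise. By (C2) and (2), $c$ is congruent modulo $m$ to
$$c'=\sum_g\frac m{m_g}\sum_\tau\zeta_{g\tau}\,\omega_{g\tau}\,\chi_{s'_{g\tau}},$$
and $|c'|\le m\Omega/a<m/2$. Since $A'\ge r+2$, we have $m\ge2^{-r-1}\varepsilon^{Ak+A'}\ge2\varepsilon^{Ak}$. So (C0) gives $0\le c<\varepsilon^{Ak}\le m/2$. Therefore $c=c'$.

Now reduce modulo $a-1$, where every $\chi_s$ is $1$. By (C1), $a-1$ divides $\sum(1-\zeta_{g\tau})\omega_{g\tau}$. This sum lies in $[0,2\Omega]$, so it vanishes. The weights are positive, so every $\zeta_{g\tau}$ equals $1$. In other words, every $s_{g\tau}$ is at distance less than $L_g$ from a multiple of $4L_g$.

At $\tau=0$ that multiple is $0$. A unit step in $\tau$ changes $s_{g\tau}$ by at most $2L_g$, so it cannot change the multiple. By connectedness, $|s_{g\tau}|<L_g$ throughout the support. Thus $s'_{g\tau}=s_{g\tau}$, and $c=c'$ is exactly (5). Taking $\tau=(0,0,L_g(1))$ gives $|j_g|<L_g/L_g(1)\le k$.

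**Step 2: $j_0^2=k$.**

By (C3), (6) and the choice of $G$,
$$\pm\chi_n\equiv\chi_{j_0}\pmod\mu,\qquad\pm\chi_{nj_0}\equiv\chi_k\pmod{\mu'}.$$
By (3), $n\equiv\pm j_0$ and $nj_0\equiv\pm k$ modulo $k$, and likewise modulo $k+2$. So $j_0^2=ku$ with $0\le u<k$, and $ku\equiv\pm k\pmod{k+2}$. As $k$ is odd, $u\equiv\pm1\pmod{k+2}$, and therefore $u=1$.

Put $e=|j_0|$ and $d=\chi_{2e}$. Both are odd, and
$$k=e^2,\qquad\sigma=\chi_e(d)\equiv\pm ed\pmod{d^3}.\tag{8}$$

**Step 3: $d^N\mid\Gamma$.**

By (6)–(8), $d$ divides $\Gamma$ and $c$. So $cY-1$ is prime to $d$, and (C4) gives $d^N\mid c$. Now use (6) again.

**Step 4: $e\mid j_g$ for all $g$.**

Let $W(E)=\sum_g(2-E^{8j_g}-E^{-8j_g})^N$. The absolute values of its coefficients sum to at most $K$. Step 3, (7) and (8) give $d\mid eW(\varepsilon)$.

The exponents of $W$ occupy at most $K$ classes modulo $4e$, so two cyclically consecutive classes are at least $4e/K$ apart. Multiply $W$ by a suitable power of $E$ and reduce modulo $E^{4e}+1$. This gives a Laurent polynomial $W^*$ whose exponents have absolute value at most $2e-2e/K+1$. The absolute values of its coefficients still sum to at most $K$.

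By (1), $eW^*(\varepsilon)/d$ lies in $\mathbb Z[\sqrt D]$. Both of its conjugates have absolute value at most
$$2eK\varepsilon^{1-2e/K}.$$
This is less than $1$ once $k_0$ is large, uniformly in $a$. Taking norms gives $W^*(\varepsilon)=0$. Since $\varepsilon>K$, the top term of a nonzero $W^*$ would dominate the others, so $W^*=0$.

Thus $E^{4e}+1$ divides $W$. Evaluating at $E=\exp(2\pi\sqrt{-1}/8e)$ gives
$$\sum_g\bigl(2-2\cos(2\pi j_g/e)\bigr)^N=0.$$
Every term is nonnegative, so $e\mid j_g$ for all $g$.

**Step 5: the equations hold.**

Put $z_g=j_g/e$. Then $z_0=\pm1$, $|z_g|<e$ and $Q_g\mid z_g$. With $F$ as in Lemma 6, setting $X=\varepsilon^e$ shows that $\Gamma=F(d)$.

The polynomial $F$ is a combination of Chebyshev polynomials of degrees at most $Ce$, where $C$ is independent of $p$. The weights in this combination have total absolute value less than $a$. So for $i<N$, the coefficient of $U^i$ in $F$ has absolute value at most
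$$a(Ce)^N<a^{2e}\le d,$$
provided $k_0$ is large.

If one of these coefficients were nonzero, Step 3 would make the lowest such coefficient divisible by $d$, which is impossible. So $U^N\mid F$. By Lemma 6, the integers $z_g/Q_g$ form a common zero of the $H_i$. Hence $p\in\mathcal S$.

### If $p\in\mathcal S$, there are solutions

Fix $p$ and a common zero $z$ of the $H_i$ with $z_0=1$. The linear forms $k,k+2,l_0,\dots,l_r$ are pairwise nonproportional, and their values at $1$ are odd and pairwise coprime. By Dirichlet's theorem, take a large prime $e$ congruent to $1$ modulo all their pairwise determinants, and put $k=e^2$. Their values at $k$ are then odd and pairwise coprime as well.

Put $j_g=eQ_gz_g$ and define $c$ by (5). Then $c>0$, and (C1), (6), (7) hold. As $e\to\infty$, Lemma 7(3) and $L_g\ge64\alpha k$ give
$$c\le\varepsilon^{(A-61\alpha)k+O(e)},\qquad y^{2A-1}\ge\varepsilon^{(A-1/2)k-O(1)}.$$
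So the inequality in (C0) holds for large $e$.

Let $d=\chi_{2e}$ and write $\sigma=d\sigma'$. By (8), $\sigma'\equiv\pm e\pmod d$. Since $e$ is prime, $d=\chi_e(\chi_2)\equiv\chi_2\not\equiv0\pmod e$ for large $e$. Thus $\gcd(d,\sigma')=1$. Lemma 6 and (6) give $d^N\mid c$. By (6) and (7), $c$ is prime to $\sigma'$.

We claim that $\sigma'$ is prime to $2k(k+2)l_0\cdots l_r$. Let $\ell$ be a prime factor of $\sigma'$. It is odd, and $\ell\nmid D$ because $\sigma\equiv1\pmod D$. So the norm-one group of $\mathbb Z[\sqrt D]/(\ell)$ is cyclic of order $\ell\pm1$.

In this group $\varepsilon^{4e^2}=-1$, whereas $\varepsilon^{4e}\ne-1$ because $\ell\nmid d$. Hence $\varepsilon$ has order $8k$, and $\ell\equiv\pm1\pmod{8k}$. In particular $\ell>k+2$. If $\ell f=\alpha k+\beta_g$ for an integer $f$, then for large $k$ we have $0<f\le\alpha<\beta_g$ and $f\equiv\pm\beta_g\pmod k$. This is impossible, and the claim follows.

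By the Chinese remainder theorem, choose $n$ with
$$n\equiv e\pmod{2^8k(k+2)l_0},\qquad n\equiv ez_g\pmod{l_g}\quad(g\ge1),\qquad cn\equiv1\pmod{\sigma'^N}.$$
Put $Z=\chi_n(G)$ and $Y=\psi_n(G)$, which completes (C0). It remains to check three conditions.

* We have $Q_gn\equiv j_g\pmod{4L_g}$ for every $g$. This gives (C2).
* Modulo $\mu$, $Z\equiv\chi_n\equiv\chi_e\equiv\gamma$. Modulo $\mu'$, $Z\equiv\chi_{ne}\equiv\chi_{e^2}$. This gives (C3).
* We have $d^N\mid c$ and $Y\equiv n\pmod{\sigma^N}$. This gives (C4). ∎

## 6. Proof of Theorem 1

The moduli in (C1)–(C4) are pairwise coprime. Congruences $\Theta^{(i)}\equiv0\pmod{M_i}$ with pairwise coprime moduli are equivalent to $M\mid\sum_i\Theta^{(i)}M/M_i$, where $M=\prod M_i$.

Put $\Delta=(G^2-1)Y^2+1$. Given $Z^2=\Delta$, conditions (C1)–(C4) therefore become the single condition
$$M\mid\Theta_0+\Theta_1Z,\qquad M=(a-1)m\mu\mu'\sigma^N,\qquad\Theta_0,\Theta_1\in\mathcal R[p,c,Y].$$
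Fix expressions for all these functions as polynomials in $x,y$, using (4) for $M$. Then $M\ge1$ at every *real* point of the conic $y^2=Dx^2+1$. Indeed, each factor $\chi_L$ there has the form $(t+t^{-1})/2$ with $t>0$.

With a new unknown $w$, put
$$R=2(y^{2A-1}-c)-1,\qquad B=1+\Theta_0^2+\Theta_1^2,$$
$$\Psi(y)=\bigl(Mw-\Theta_0-MRB(\Delta+1)\bigr)^2-(\Theta_1+MRB)^2\Delta.$$

Consider a real point of the conic at which $|R|\ge1$. There $\Theta_1+MRB\ne0$. So $\Psi(y)=0$ holds exactly when some real $Z$ satisfies
$$Z^2=\Delta,\qquad w=\frac{\Theta_0+\Theta_1Z}M+RB\,(Z^2+Z+1).\tag{9}$$
Since $Z^2+Z+1\ge\max(3/4,|Z|)$ and $\frac43|\Theta_0|+|\Theta_1|<B$, the last term of (9) dominates. Thus $w$ is nonzero and has the sign of $R$.

The product $\Psi(y)\Psi(-y)$ is a polynomial in $y^2$. Substitute $y^2=Dx^2+1$, and clear the denominators, which are nonvanishing polynomials in $a$. This gives an integer polynomial $P_0(p,x,c,Y,w)$.

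Suppose $P_0=0$ with $x,c,w\in\mathbb N$ and $Y\in\mathbb Z$, and let $y=\sqrt{Dx^2+1}\ge1$. At the point $(x,-y)$ we have $R\le-3$, so $\Psi(-y)=0$ would force $w<0$. Hence
$$\Psi(y)=0\ne\Psi(-y).$$
By conjugation, this is impossible for irrational $y$. So $y$ is an integer, and $(y,x)=(\chi_\kappa(a),\psi_\kappa(a))$ for some $\kappa\ge0$.

All elements of $\mathcal R$ now take integer values, and $R$ is odd, so (9) applies. Its solution $Z$ is rational because $\Theta_1+MRB\ne0$. Since $Z^2=\Delta$, it is an integer. Then (9) gives $M\mid\Theta_0+\Theta_1Z$ and $R>0$. Thus (C0)–(C4) hold with $k=2\kappa+1$.

Conversely, given a solution of (C0)–(C4), formula (9) defines a natural number $w$ with $P_0=0$.

Finally, substitute $x=x_1+\psi_{k_0}(a)$, which forces $k\ge k_0$. Multiply the resulting polynomial by its image under $Y\mapsto-Y$, so that $Y$ may range over $\mathbb N$. By Proposition 8, the product represents $\mathcal S$ with the four natural unknowns $x_1,c,Y,w$. ∎

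## 7. Proof of Theorem 2

We keep the notation of Lemma 4 and discard all other notation. Write $\|\xi\|$ for the distance from $\xi$ to the nearest integer.

Matiyasevich and Robinson encode a solution by two integers, a base and a code. We store both in one integer $v=b^K+w$, and recover the required expressions in $b$ and $w$ from the fractional parts of powers of $v^{1/K}$.

### Coding the equations

Put $n=2^{r+1}$. Let $\mathcal J$ be the following list of polynomials in $X^{-1}$ and $U$:

* $UX^{-i}$, for $0\le i\le n$ with $i\notin\{1,2,4,\dots,2^r\}$;
* $UX^{-1}-1$;
* $U^{\nu_i}\sum_gb_{ig}(p)X^{-\nu_i2^g}$, for $1\le i\le h$.

Let $W\in\mathbb Z[X]$ have degree at most $n$. The constant terms of all $J(X^{-1},W(X))$, $J\in\mathcal J$, vanish exactly when
$$W=\sum_gz_gX^{2^g},\qquad z_0=1,\qquad H_i(z)=0\ \text{ for all }i.\tag{10}$$
Here we use that $2^{g'}+2^{g''}=2^{g+1}$ forces $g'=g''=g$.

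### One variable in place of two

Fix a prime $K=4M+1$ with $M\ge8n+10$, and put $Q=(2K)!$. For a positive integer $v$, let
$$\theta=v^{1/K},\qquad b=\text{the integer nearest to }\theta,\qquad w=v-b^K,\qquad u=Qw,\qquad B=b^8.$$
We consider only
$$v\ge v_0(p):=\Bigl(C\bigl(1+\textstyle\sum_{i,g}b_{ig}(p)^2\bigr)\Bigr)^K,$$
where $C$ is a sufficiently large integer. In particular $|b_{ig}(p)|\le\theta$. Unless stated otherwise, implied constants depend neither on $p$ nor on $C$.

Our first test is
$$\|\theta\|<\theta^{-3M}.\tag{11}$$
It implies $w=O(\theta^M)$. For $1\le s<K$, expand $\theta^{\nu K-s}=b^{\nu K-s}(1+wb^{-K})^{\nu-s/K}$ by the binomial series. Up to errors $O(\theta^{3M-K})=O(\theta^{-M-1})$, this gives
$$\begin{aligned}
\theta^{-s}&\approx b^{-s},\\
K\theta^{K-s}&\approx Kb^{K-s}+(K-s)\,wb^{-s},\\
2K^2\theta^{2K-s}&\approx2K^2b^{2K-s}+2K(2K-s)\,wb^{K-s}+(2K-s)(K-s)\,w^2b^{-s}.
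\end{aligned}$$
On each right side, all terms except the last are integers. Also $K-s$ and $2K-s$ divide $Q$. So for $\nu=0,1,2$, the number $u^\nu b^{-s}$ agrees modulo $1$ with a fixed integer multiple of $\theta^{\nu K-s}$, up to $O(\theta^{-M-1})$.

Taking linear combinations gives Laurent polynomials $f_i,f_J\in\mathbb Z[p][\theta^{\pm1}]$ such that, whenever (11) holds,
$$\begin{aligned}
f_i(\theta)&\equiv uB^{-i}+O(\theta^{-M})\pmod1&&(1\le i\le n+1),\\
f_J(\theta)&\equiv B^{-1}J(B^{-1},u)+O(\theta^{-M})\pmod1&&(J\in\mathcal J).
\end{aligned}\tag{12}$$
They have degree less than $2K$ in $\theta$, and their values are $O(v^2)$ for all $v\ge v_0(p)$. Our remaining tests are
$$\|f_i(\theta)\|<\theta^{-7}\quad(1\le i\le n+1),\qquad\|f_J(\theta)\|<\theta^{-9}\quad(J\in\mathcal J).\tag{13}$$

**Lemma 9.** *If some $v\ge v_0(p)$ satisfies (11) and (13), then $p\in\mathcal S$. Conversely, if $p\in\mathcal S$, there is such a $v$ that is not a $K$-th power.*

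*Proof.* Suppose the tests hold. Let $u_i$ be a residue of $u$ modulo $B^i$ of least absolute value, so that $u_0=0$. By (12) and (13), $u_i=O(bB^{i-1})$ for $1\le i\le n+1$. The integers $W_i=(u_{i+1}-u_i)/B^i$ are therefore $O(b)$. The polynomial $W=\sum_{i=0}^nW_iX^i$ satisfies $u\equiv W(B)\pmod{B^{n+1}}$.

For $J\in\mathcal J$, the coefficients of $J(X^{-1},W(X))$ are integers of size $O(b^3)$. Let $c_J$ be its constant term. Since $J$ has degree at most $n$ in $X^{-1}$,
$$B^{-1}J(B^{-1},u)\equiv B^{-1}J(B^{-1},W(B))\equiv c_Jb^{-8}+O(b^{-13})\pmod1.$$
If $c_J\ne0$ and $C$ is large, this is at distance at least $b^{-8}/2$ from $\mathbb Z$, contradicting (12) and (13). So every $c_J$ vanishes, and (10) gives $p\in\mathcal S$.

Conversely, fix $p\in\mathcal S$ and $W$ as in (10). Constants may now depend on both. Let $b\to\infty$ through multiples of $Q$. Put $w=W(b^8)/Q$, a nonzero integer of size $O(b^{4n})$, and put $v=b^K+w$. Then
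$$0<|\theta-b|=O(b^{4n-4M}).$$
So (11) holds, and $v$ is not a $K$-th power. Moreover,
$$\|uB^{-i}\|=O(b^{-8}),\qquad\|B^{-1}J(B^{-1},u)\|=O(b^{-16}).$$
By (12), the tests (13) hold for large $b$. ∎

### One polynomial inequality

List the tests (11) and (13) as $\|F_i(\theta)\|<\delta_i$ for $1\le i\le I$. Each $\delta_i<1/2$ is a negative integer power of $\theta$. Put $\alpha_i=F_i(\theta)+iv^3$. The $i$-th test fails exactly when the interval
$$[\alpha_i+\delta_i,\ \alpha_i+1-\delta_i]$$
contains an integer. Since $F_i(\theta)=O(v^2)$, these intervals are pairwise disjoint and lie in $[0,v^4]$, provided $C$ is large.

Recall that $v=\theta^K$, and choose $t\in\mathbb N$ so that
$$q(p,x,\theta)=\theta^t\prod_{i=1}^I(x-\alpha_i-\delta_i)(x-\alpha_i-1+\delta_i)$$
lies in $\mathbb Z[p,x,\theta]$. By disjointness, $q>0$ exactly when $x$ lies outside all the intervals. So all the tests hold if and only if $q>0$ for every $x\in\mathbb N$, and it suffices to check $x\le v^4$.

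The norm
$$P_1(p,v,x)=\prod_{\zeta^K=1}q(p,x,\zeta\theta)$$
is an integer polynomial in $p$, $x$ and $v=\theta^K$. Because $K$ is odd, the factors with $\zeta\ne1$ form complex conjugate pairs, and their product is nonnegative. Hence $P_1>0$ implies $q>0$.

If $v$ is not a $K$-th power, then $X^K-v$ is irreducible over $\mathbb Q$, since $K$ is prime. In that case $q\ne0$ forces all the conjugate factors to be nonzero, so $q>0$ implies $P_1>0$.

By Lemma 9, the polynomial $P(p,v,x)=P_1(p,v+v_0(p),x)$ satisfies Theorem 2, with the optional bound $x\le(v+v_0(p))^4$. ∎
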